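# A Necessary and Sufficient Condition for Global Boundary Controllability and Prescribed-Time Stabilization of 1-D Semilinear Parabolic PDEs

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine when one Dirichlet input can steer the PDE $u_t=u_{xx}+f(u)$ from every bounded state to every bounded trajectory in arbitrarily short time. The class considered includes every $C^1$ nonlinearity with $f(0)=0$ for which $f(u)/u$ is monotone near $+\infty$ and near $-\infty$. In this class, the only obstruction is absorption of Keller–Osserman type. Sources need no growth bound and no symmetry: $|u|^{p-1}u$, $\sinh u$, $e^u-1$ and $ue^{u^2}$ all give controllable systems. The same condition characterizes global stabilization in prescribed time by sampled-data boundary feedback. The proof compares bang-bang extremals with traveling waves.

**Keywords:** Parabolic PDEs, boundary control, blow-up, global controllability, zero number.

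## 1. Introduction

Global boundary stabilization of semilinear parabolic PDEs usually rests on a restriction of the destabilizing term. The small-gain designs of Karafyllis and Krstic [9] require linear growth with a limited coefficient. Their later work [10] treats a class of superlinear reaction-diffusion PDEs. Fernández-Cara and Zuazua [6] exhibited nonlinearities of size $|u|\log^p|u|$, $p>2$, for which no control prevents blow-up, and such examples have been taken as evidence that growth must be restricted. This raises the question of which nonlinearities a boundary input can overcome.

The controllability literature gives partial answers. Small-time global controllability holds for growth $o(|u|\log^{3/2}|u|)$ [6], and it fails under strong absorption [2]. Steady states in the same connected component can be joined in large time [5]. Null controllability for the family $\pm u\log^p(2+|u|)$ was recently proved, in every dimension, for $1<p<2$ by Le Balc'h [13] and for $p=2$ by Chorfi, Et-tahri and Maniar [3].

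The closest work is that of Lü and Wang [14]. They answered a question of Coron [4] by proving small-time global controllability to trajectories for $f(u)=u^3$ on an interval. Their proof uses the scaling of the cubic to derive a limit equation for a normalized amplitude.

The present paper gives a necessary and sufficient condition for a general class of nonlinearities. It contains the theorem of [14] and shows that the growth of a source is irrelevant. The proof has three steps:

1) We truncate $f$ and minimize a terminal error over inputs of amplitude at most $M$. If the target is missed, the optimal input is bang-bang, and the error has more surviving nodal domains than the input has pulses.
2) Comparison with traveling waves shows that these domains occupy a fixed amount of space-time area at each of many length scales. For large $M$ there is not enough room, so the target is reached.
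3) Comparison with steady states shows that the truncation is inactive.

Several ingredients have precedents. Doubling the interval, using a free reference solution, and bounding the slope at the non-actuated end through the first nodal domain all appear in [14]. A preliminary transfer to a state of one sign is used in [12]. Counting the switches of parabolic bang-bang controls is classical (see [8]).

Section 2 presents an example, Section 3 states the results, and Section 4 describes the construction of the input. The proofs are in Section 5. Section 6 returns to the example, and Section 7 lists what remains open.

**Notation.**

* $u[t]$ is the profile $u(t,\cdot)$, $\|\cdot\|$ is the sup norm, $|S|$ is the Lebesgue measure of $S$, and $r_+=\max(r,0)$.
* A *solution* is a bounded mild solution with bounded data. Solutions are unique, continuous in time with values in $L^2$, and classical in the interior. They obey the comparison principle.
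* An ordered family of points is *alternating* for a function if its values there are nonzero and alternate in sign.

## 2. A Motivating Example

Consider the control system

$$u_t=u_{xx}+f(u),\qquad x\in(0,1),\tag{2.1}$$

$$u(t,0)=0,\qquad u(t,1)=U(t).\tag{2.2}$$

Other lengths and diffusion coefficients reduce to this case by scaling. A standard model of thermal runaway is

$$f(u)=\mu(e^u-1),\qquad \mu>\pi^2.\tag{2.3}$$

Suppose that $u[0]\ge0$ and $U\ge0$. By Jensen's inequality, $z=\frac\pi2\int_0^1u\sin(\pi x)\,dx$ satisfies $\dot z\ge\mu(e^z-1)-\pi^2z$. Every nontrivial solution of this kind therefore blows up.

A strongly negative input can arrest the runaway, but it leaves a very cold state. Heating that state quickly back to zero risks a second ignition. The nonlinearity (2.3) satisfies none of the growth conditions in [3,6,9,13], and it has neither the symmetry nor the scaling of the cubic.

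## 3. Global Controllability and Stabilization

Let $f\in C^1(\mathbb R)$ with $f(0)=0$, and put

$$q(u)=\frac{f(u)}u,\qquad q(0)=f'(0),\qquad F(u)=\int_0^uf(y)\,dy .$$

We call $s=1$ and $s=-1$ the positive and negative *ends*.

**(A)** *There are constants $\Lambda\ge1$ and $u_*>0$ such that, at each end $s$, one of the following holds:*

* *$|q(su)|\le\Lambda\log(e+u)$ for all $u\ge0$ (a logarithmic end);*
* *as $u\to\infty$, $q(su)$ tends to $+\infty$ (a source end) or to $-\infty$ (an absorbing end), and*

$$|q(su)|\le\Lambda|q(sy)|\quad\text{for }0\le u\le y,\ y\ge u_*.\tag{3.1}$$

Assumption (A) limits the oscillation of $q$ at infinity and puts no bound on its size. It holds whenever $q$ is eventually monotone at each end.

**Theorem 3.1 (Characterization of Small-Time Global Controllability):** *Under (A), the following statements are equivalent for system (2.1), (2.2).*

**(a)** *The potential $F$ satisfies*

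$$\int_0^\infty\frac{du}{\sqrt{1+(-F(su))_+}}=\infty\quad\text{for }s=1\text{ and }s=-1.\tag{3.2}$$

**(b)** *For every $T>0$, every solution $\hat u$ on $[0,T]$ and every initial state in $L^\infty(0,1)$, there is an input $U\in L^\infty(0,T)$ for which the solution exists on $[0,T]$ and satisfies $u[T]=\hat u[T]$.*

**(c)** *Statement (b) holds for $\hat u=0$.*

**Corollary 3.2 (Global Stabilization in Prescribed Time):** *Under (A), condition (3.2) is necessary and sufficient for the following property. For every $T>0$ there are a map $k:L^\infty(0,1)\to L^\infty(0,T)$ and a nondecreasing function $\kappa$, with $\kappa(r)=O(r)$ as $r\to0$, such that the sampled-data feedback*

$$U(t)=\big(k(u[iT])\big)(t-iT),\qquad iT\le t<(i+1)T,\quad i=0,1,\dots$$

*gives, for every initial state in $L^\infty(0,1)$, a global solution with*

$$\|u[t]\|\le\kappa(\|u[0]\|)\ \text{ for }t\ge0,\qquad u[t]=0\ \text{ for }t\ge T.$$

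**Remark:** Condition (3.2) holds automatically at logarithmic ends and at source ends. Define

$$h_s(u)=\max_{0\le y\le u}|q(sy)|.$$

At an absorbing end, (3.1) gives $u^2h_s(u/2)/(4\Lambda)\le-F(su)\le u^2h_s(u)$ for large $u$. There (3.2) is equivalent to

$$\int^\infty\frac{du}{u\sqrt{h_s(u)}}=\infty,\tag{3.3}$$

which is the failure of the Keller–Osserman condition [11,16].

## 4. Construction of the Input

Assume (A) and (3.2). Enlarge $\Lambda$ so that $q(su)\le\Lambda\log(e+u)$ also holds at absorbing ends. We distinguish two cases.

**Case I:** $\limsup_{u\to\infty}\min(q(u),q(-u))/\log u=+\infty$. Both ends are then sources.

**Case II:** Otherwise. Enlarging $\Lambda$ again, we have

$$\min(q(u),q(-u))\le\Lambda\log(e+u)\quad\text{for }u\ge0.\tag{4.1}$$

If some end is neither logarithmic nor absorbing, we may assume that the positive end is of this kind, by replacing $u$ with $-u$.

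We work on $[0,2]$, and the input for (2.1), (2.2) will be the trace $u(t,1)$. Fix the following data:

* a tolerance $\varepsilon\in(0,1]$;
* a state $u_0\in C^1([0,2])$ vanishing at both endpoints;
* a solution $\bar u$ of the PDE on $[0,T]\times[0,2]$ with zero boundary values.

We require, for some $Y\ge1$, that

$$|u_0|,|u_0'|,|\bar u|,|\bar u_x|\le Y,\qquad T\le\theta:=\frac1{20\Lambda^2},\qquad TC_1\le1,\tag{4.2}$$

where $C_1=\max_{|y|\le Y+1}|f(y)|$. In Case II we also require $u_0\le\bar u[0]$. The proof of Theorem 3.1 shows how to reach this situation.

Let $R\ge M>Y$. Choose a smooth, odd, nondecreasing function $\chi$ that is the identity on $[-R,R]$, is constant near $\pm\infty$, and satisfies $|\chi(u)|\le|u|$. Then $f_R(u)=uq(\chi(u))$ is $C^1$ and globally Lipschitz. Consider

$$u_t=u_{xx}+f_R(u),\quad u[0]=u_0,\quad u(t,0)=0,\quad u(t,2)=U(t),\quad |U|\le M.\tag{4.3}$$

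Put $v=u-\bar u$. Choose a continuous function $\sigma:[0,2]\to[\varepsilon,2M]$ with $\sigma=\varepsilon$ on $[0,1]$ and $\sigma(2)=2M$. Define

$$J(U)=\int_0^2\big(|v(T,x)|-\sigma(x)\big)_+^2\,dx .$$

A solution of (4.3) is called *alternating* if, for some $N\ge1$:

* $(0,T)$ splits into $N$ consecutive intervals, called *pulses*, on which $U$ takes the values $M$ and $-M$ in turn, starting with either one;
* there are points $y_0<\dots<y_N$ in $(0,2)$ that are alternating for $v[T]$ and satisfy $|v(T,y_j)|>\varepsilon$.

**Proposition 4.1 (Structure of Minimizers):** *The functional $J$ attains its minimum. If the minimum is positive, then the corresponding solution is alternating.*

**Proposition 4.2 (Alternation Is Impossible for Large Inputs):** *There is $M_0=M_0(f,Y,T,\varepsilon)$ such that (4.3) has no alternating solution when $R\ge M\ge M_0$.*

**Proposition 4.3 (The Truncation Is Inactive):** *There is $R_0=R_0(f,M,T)\ge M$ such that, for $R\ge R_0$, every solution of (4.3) with $\|u[T]\|\le3M$ satisfies $|u|\le R_0$ on $[0,T]\times[0,1]$.*

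Take $M=M_0$ and then $R=R_0$. A minimizer has $J=0$, so its restriction to $[0,1]$ solves the original PDE and satisfies

$$|u(T,x)-\bar u(T,x)|\le\varepsilon\quad\text{for }x\in[0,1].\tag{4.4}$$

## 5. Proofs of Main Results

We use three standard facts. In the first two, $z$ is a bounded strong solution of $z_t=z_{xx}+a(t,x)z$ in a rectangle, with $a$ bounded. It is continuous up to the parabolic boundary except at finitely many points, which do not affect the maximum principle.

A *path* is the graph of a continuous function $x=\pi(t)$, followed backward in time. Paths on which $z$ has opposite signs cannot cross. The *backward set* $G$ of a point where $z\ne0$ consists of the interior points that can be reached from it by paths on which $z\ne0$.

**Fact I (Maximum principle; compare [15]):** *The set $G$ is open, and its time sections are unions of nodal intervals of $z$. The comparison principle holds on $G\cap\{t>t'\}$, with the boundary inequality required only where $z=0$, at $t=t'$, and on the lateral sides of the rectangle. In particular, some path on which $z\neq0$ joins the given point to the parabolic boundary.*

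Indeed, at every other point of the closure, all nearby earlier points belong to $G$, so the usual proof applies.

**Fact II (Angenent [1]):** *Let $z\not\equiv0$, and suppose that on each lateral side $z$ vanishes identically or nowhere. After the initial time, the number of zeros of $z[t]$ is finite and nonincreasing. It drops strictly at each multiple zero, including one on a lateral side.*

**Fact III (Lipschitz case [6,7]):** *Let $\tau,\lambda>0$. There is $C$ with the following property. If $a(t,x,z)$ is measurable, continuous in $z$ and bounded by $\lambda$, then every bounded state of $z_t=z_{xx}+a(t,x,z)z$ with boundary conditions (2.2) can be steered to zero in time $\tau$, with $\|z[t]\|\le C\|z[0]\|$.*

Fact III is obtained from the linear $L^\infty$ cost estimate and fixed point argument of [6], by using a control supported in $(1,2)$ and restricting to $(0,1)$.

**Proof of Proposition 4.1:** Solutions of (4.3) are bounded uniformly in $U$. A barrier at $x=2$ gives

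$$|u(t,x)|\le M+C_R(2-x),\tag{5.1}$$

with $C_R$ independent of $U$. Weak-* convergence of inputs implies locally uniform convergence of solutions on $[0,T]\times[0,2)$. Hence a minimizer $U$ exists.

Suppose that $J(U)>0$. Let $p$ solve $-p_t=p_{xx}+f_R'(u)p$ with zero boundary values and

$$p[T]=\operatorname{sgn}(v[T])\,(|v[T]|-\sigma)_+ .$$

This datum is nonzero and continuous, and by (5.1) it vanishes near the endpoints. It has a finite number $n$ of sign changes, because each one requires $v[T]$ to cross $[-\varepsilon,\varepsilon]$. Thus $v[T]$ has $n+1$ alternating points at which $|v[T]|>\varepsilon$. Let $s$ be the sign at the last of them.

The derivative of $J$ in a direction $V$ is $-2\int_0^Tp_x(t,2)V(t)\,dt$. Therefore $U=M\operatorname{sgn}p_x(t,2)$ wherever $p_x(t,2)\ne0$.

Apply Facts I and II in reversed time. The profile $p[t]$ has at most $n$ sign changes, and $p_x(\cdot,2)$ has at most $n$ zeros in $(0,T)$. So $U$ consists of $N\le n+1$ pulses. If $N\le n$, we are done.

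If $N=n+1$, then $p[t]$ has exactly $n$ sign changes for $t$ near $T$. By Fact I its sign pattern is that of $p[T]$. Hence $p[t]$ has sign $s$ near $x=2$, and the last pulse equals $-sM$. A point close to $x=2$ then supplies one more alternating point. ◁

We now prepare the proof of Proposition 4.2. Fix an alternating solution and let $s_j=\operatorname{sgn}v(T,y_j)$. The *hump* $D_j$ is the backward set of $(T,y_j)$ for $v$. Its section $D_j(t)$ is nonempty exactly on an interval $(\tau_j,T)$. Define its width and height by

$$w_j(t)=|D_j(t)|,\qquad a_j(t)=\sup_{x\in D_j(t)}s_ju(t,x)\ge-Y.$$

Since paths of opposite signs cannot cross, the sections are disjoint and ordered from left to right. In particular, $D_j$ stays away from $x=2$ for $t>\tau_{j+1}$.

If $\tau_j>0$, Fact I shows that $\tau_j$ is the start of a pulse and that $D_j(t)$ extends to $x=2$ just after $\tau_j$. Hence $\tau_{j+1}>\tau_j$ if $j<N$. As there are only $N-1$ switching times,

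$$\tau_0=\tau_1=0,\qquad \tau_j\le\text{the starting time of pulse }j\quad(1\le j\le N).\tag{5.2}$$

**Lemma 5.1 (Slope at the Non-Actuated End):** *For $0<t<T$ we have $a_0(t)\le Y+1$ and $|u_x(t,0)|\le K:=Y+C_1$.*

**Proof:** Take $x<\sup D_0(t)$ with $v(t,x)\neq0$, and let $s$ be the sign of $v(t,x)$. By (5.2), the backward set $G$ of this point is separated from $x=2$, at positive times, by paths in $D_0$ or $D_1$.

Where $v=0$ we have $|u|=|\bar u|\le\min(Y,Yx)$, and $u_0$ obeys the same bound. Comparison on $G$ first gives $su\le Y+C_1t\le Y+1$. Since $su>s\bar u$, it follows that $|f(u)|\le C_1$ on $G$. A second comparison gives $su\le Kx-C_1x^2/2$. Thus $|u(t,x)|\le Kx$ for all $x<\sup D_0(t)$. ◁

Put $I=[T/4,T/2]$. The next lemma says that a hump of moderate height must often be wide in order to survive until time $T$.

**Lemma 5.2 (Width of Surviving Humps):** *Let $j<N$, $A\ge4Y$, $\lambda\ge\max_{|y|\le4Y}|f'(y)|$ and $\delta>0$. Suppose that $Ae^{\lambda\delta}\le M$ and*

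$$q(s_jy)\le\lambda\ \text{ for }0\le y\le Ae^{\lambda\delta},\qquad\lambda\delta\le\tfrac18,\qquad\delta\big(1+\log(A/\varepsilon)\big)\le\tfrac T4 .$$

*Then*

$$\big|\{t\in I:\ t>\tau_{j+1},\ a_j(t)\le A\}\big|\le5\,\big|\{t\in(0,T):\ w_j(t)>\sqrt\delta/4\}\big|.\tag{5.3}$$

**Proof:** Let $b(t)=\sup_{D_j(t)}|v|$, so that $|b-a_j|\le Y$. Consider a window $[t,t+\delta]$ with $t>\tau_{j+1}$ and $a_j(t)\le A$. By comparison, $s_ju\le Ae^{\lambda\delta}$ on $D_j$ throughout the window. Treating $|u|\le4Y$ and $|u|>4Y$ separately, we obtain

$$|v|_t\le|v|_{xx}+2\lambda|v|\quad\text{on this part of }D_j.$$

So $\log b$ increases by at most $1/4$ across the window.

Call the window *wide* if $w_j>\sqrt\delta/4$ throughout its first half. If it is not wide, compare with the heat equation on $\mathbb R$, starting from a time in the first half at which $w_j\le\sqrt\delta/4$. This gives

$$b(t+\delta)\le e^{1/4}\,\frac{\sqrt\delta/4}{\sqrt{2\pi\delta}}\,b(t)\le e^{-2}b(t).$$

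Let $S$ be a compact subset of the set on the left of (5.3). Starting at $\min S$, lay consecutive windows until $a_j>A$ at the end of a window, or until no further window fits in $(0,T)$. Call this a run. Begin the next run at the next point of $S$, and continue. Finitely many disjoint runs cover $S$.

Consider a run of $n$ windows, and let $\Delta$ be the change of $\log b$ across it.

* If the run ends with $a_j>A$, then $\Delta\ge\log\frac{A-Y}{A+Y}\ge-1$.
* Otherwise it ends within $\delta$ of $T$, and there $b\ge e^{-1/4}\varepsilon$. Then $n\ge T/(4\delta)$ and $\Delta\ge-1-\log(A/\varepsilon)$.

In both cases $\Delta\ge-n$. If $n'$ of the windows are wide, then $n'/4-2(n-n')\ge-n$, so $n'\ge4n/9$. Each wide window contributes at least $\delta/2$ to the measure on the right of (5.3). Summing over the runs and exhausting by compact sets $S$ proves (5.3). ◁

Define

$$m(\rho)=\sum_j\big|\{t\in(0,T):w_j(t)>\rho\}\big|.$$

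Since the humps are disjoint,

$$\int_0^\infty m(\rho)\,d\rho=\sum_j|D_j|\le2T.\tag{5.4}$$

We shall prove the following statement, whose constants depend only on the fixed data $f,Y,T,\varepsilon$.

**(W)** *There is $\eta>0$, and there are intervals $(\alpha,\beta)$ with $\alpha>0$ and $\beta$ arbitrarily small, such that $\int_\alpha^\beta m(\rho)\,d\rho\ge\eta$ for every alternating solution with $R\ge M\ge M(\alpha,\beta)$.*

Proposition 4.2 follows from (W). Choose more than $2T/\eta$ disjoint intervals of this kind, and let $M_0$ exceed all their thresholds. An alternating solution would then contradict (5.4).

Our comparison solutions are the traveling waves $W(x+ct+\mathrm{const})$, where $c>0$ and

$$W''-cW'+f(W)=0.\tag{5.5}$$

The energy $\mathcal E=W'^2/2+F(W)$ satisfies $\mathcal E'=cW'^2\ge0$. On a range where $F\ge-C_F$, it also satisfies

$$\mathcal E'\le2c(\mathcal E+C_F).\tag{5.6}$$

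Lemma 5.1 has the following consequence.

**(B)** *If a wave vanishes at $(t',0)$ with $|W'|>K$, then $u-W$ has the sign of $-W'$ at all nearby points $(t,x)\ne(t',0)$ with $t\ge t'$ and $x\ge0$.*

**Proof of Proposition 4.2 in Case I:** Here $F$ is bounded below, and $F(su)$ eventually increases to infinity. Fix $c=12/T$ and $\Gamma=4e^{16c}$. For large $P$, define $0<B_s<\hat B_s$ by

$$F(sB_s)=P^2/4,\qquad F(s\hat B_s)=P^2 .$$

There are $u_n\to\infty$ and $k_n\to\infty$ with $q(\pm u_n)\ge k_n\log u_n$. For $P^2=k_nu_n^2(\log u_n)/\Lambda$, inequality (3.1) gives $\hat B_s\le2u_n$. We take $P$ large in this sequence, along which

$$\hat B_s^2\log\hat B_s=o(P^2).\tag{5.7}$$

Let $M>\max_s\hat B_s$ and $E=P^2/(4\Gamma^2)$. Identify a wave with the point $(W(0),W'(0))\in\mathbb R^2$, and put

$$\Omega=\{E\le\mathcal E(0)\le\Gamma E\}.$$

By (5.6), waves in $\Omega$ satisfy $E\le\mathcal E\le P^2/4$ on $[0,8]$. Hence $-B_{-1}\le W\le B_1$ and $|W'|\le P$ there. Also $|W'|>K$ wherever $|W|\le Y$. In particular, $|\Omega|=o(P^2)$.

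*Step 1: Counting.* Fix $t\in I$ in the interior of pulse $k$. By (5.2), $t>\tau_{j+1}$ for $0\le j<k$. For these $j$, choose $x_j\in\overline{D_j(t)}$ with $s_ju(t,x_j)=a_j(t)$.

For $W\in\Omega$, let $d(W)$ be the number of indices $j<k$ such that

$$s_jW(x_j+ct)\ge a_j(t).\tag{5.8}$$

Let $Z(W)$ be the number of zeros of $W$ in $(2,3)$. We claim that

$$2d(W)\ge Z(W)-5.\tag{5.9}$$

Put $z=u-W(x+ct)$, as a function of both variables. Where (5.8) fails, $z(t,x_j)$ has sign $s_j$. Thus $z[t]$ has at least $k-2d(W)$ alternating points.

Let $t_1<\dots<t_l$ be the zeros of $z(\cdot,0)$ in $(0,t)$. If $Z_0$ is the number of zeros of $W$ in $[0,2]$, then $l\ge Z_0-1+Z(W)$, because $ct\ge3$.

Start a path at each time $t_i$, from a point very close to $x=0$. By (B), its sign is that of $z(\cdot,0)$ just after $t_i$. Also start paths from the alternating points at time $t$, discarding the first point if it has the sign of the $l$-th path.

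None of these paths ends on $x=0$. Indeed, the $i$-th path has the opposite sign to $z(\cdot,0)$ on $(t_{i-1},t_i)$, where $t_0=0$. At earlier times it lies to the right of the $(i-1)$-th path. The same reasoning applies to the paths starting at time $t$.

We obtain at least $k-2d(W)-1+l$ alternating endpoints along the segment $\{0\}\times[0,2]$ followed by $(0,t]\times\{2\}$. The second segment carries at most $k$ of them, since $M>|W|$.

On each passage of $W$ through $[-Y,Y]$, the function $u_0-W$ is strictly monotone. Outside these passages it has the sign of $-W$. There are at most $Z_0+2$ passages in $[0,2]$, so the first segment carries at most $Z_0+3$ endpoints. This proves (5.9).

*Step 2: Averaging.* The flow of (5.5) multiplies area by $e^{c\xi}$. Hence the set of waves in $\Omega$ that satisfy (5.8) has area at most $2P(B_{s_j}-a_j(t))_+$.

For $2<\xi<3$ and $\Gamma E\le r^2\le2\Gamma E$, the wave with $W(\xi)=0$ and $W'(\xi)=r$ belongs to $\Omega$, by (5.6). The map $(\xi,r)\mapsto(W(0),W'(0))$ has Jacobian of modulus $|r|e^{-c\xi}$. The area formula gives $\int_\Omega Z\ge e^{-3c}\Gamma E\ge E$.

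Integrate (5.9) over $\Omega$ and use $|\Omega|=o(E)$. We get

$$\sum_{j<N,\ \tau_{j+1}<t}\big(B_{s_j}-a_j(t)\big)_+\ge\frac P{32\Gamma^2}\quad\text{for almost every }t\in I.\tag{5.10}$$

*Step 3: From heights to widths.* Fix $j$, write $s=s_j$, and let $-Y<y<B_s$. Put

$$\ell=\frac{\hat B_s-y}3,\qquad A=\hat B_s-\ell,\qquad\lambda=\frac{2\Lambda P^2}{\ell A},\qquad\delta=\frac{\ell^2}{16\Lambda P^2}.$$

For large $P$ we have $A\ge y$ and $A\ge\hat B_s/2\ge\ell$. Hence $\lambda\delta=\ell/(8A)\le1/8$ and $Ae^{\lambda\delta}\le A+\ell/2$.

Since $\int_{A+\ell/2}^{\hat B_s}r\,q(sr)\,dr\le P^2$, we have $q(sr)\le2P^2/(\ell A)$ somewhere on this interval. By (3.1), $q(sr)\le\lambda$ for $0\le r\le A+\ell/2$. The remaining hypotheses of Lemma 5.2 follow from (5.7), uniformly in $y$. With $\omega=1/(48\sqrt\Lambda)$, the lemma gives

$$\big|\{t\in I:\ t>\tau_{j+1},\ a_j(t)\le y\}\big|\le5\,\big|\{t:\ w_j(t)>\omega(\hat B_s-y)/P\}\big|.$$

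Integrate over $y\in(-Y,B_s)$, sum over $j$, and use (5.10). The result is

$$\int_\alpha^\beta m(\rho)\,d\rho\ge\frac{\omega T}{640\,\Gamma^2},\qquad\alpha=\frac\omega P\min_s(\hat B_s-B_s),\quad\beta=\frac\omega P\max_s(\hat B_s+Y).$$

The lower bound does not depend on $P$, and $\beta\to0$ by (5.7). This proves (W) in Case I. ◁

In Case II the waves need not oscillate, and we use a succession of fast waves instead. Put $\Theta=e^{\theta c^2}$. At speed $c$, call an end $s$

* *mild* if it is absorbing, or if $h_s(\Theta^4)\le c^2/4$;
* *reflecting* if it is a source end and $q(su)\ge c^2$ for $u\ge\Theta^{1/2}$.

Call $c$ *admissible* if the negative end is mild and the positive end is mild or reflecting.

There are arbitrarily large admissible speeds. Logarithmic and absorbing ends are mild for all large $c$. If the positive end is of neither kind, then $q(u_n)/\log u_n\to\infty$ for some $u_n\to\infty$. Define $c$ by $\Theta^{1/2}=u_n$. For large $n$, (3.1) makes the positive end reflecting. Then (4.1) forces $q(-\Theta^4)\le5\Lambda\theta c^2$. If the negative end is a source, (3.1) shows that it is mild.

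From now on, $c$ is admissible and large in terms of $f,Y,T,\varepsilon$.

**Lemma 5.3 (Fast Waves):** *Let $W$ solve (5.5) with $W(0)=0$ and $|W'(0)|=P\in[\Theta,\Theta^3]$.*

**(i)** *Consider either $[0,3]$ or $[-3,0]$, and let $s$ be the sign that $W$ takes there near $0$. If the end $s$ is mild, then on this interval*

$$P|\xi|e^{c\xi/2}\le sW(\xi)<H,\qquad\text{where }H=H_s(P)\text{ is defined by}\quad\int_P^H\frac{du}{u\,(c+\sqrt{h_s(u)})}=8.$$

*If the end is not absorbing, then $H\le Pe^{12c}$. If it is absorbing, the solution of $\dot y=q(sy)y$, $y(0)=H$, satisfies $y\le Pe^{16c}$ after time $16\Lambda/c$.*

**(ii)** *If the positive end is reflecting and $W'(0)=P$, then $W$ has a first positive zero $\xi_1\le1/2$, and $P\le|W'(\xi_1)|\le Pe^c$.*

*On these intervals, $|W'|>K$ wherever $|W|\le Y$.*

**Proof:** (i) At an absorbing end, $H$ exists by (3.3). At any other mild end, $\sqrt{h_s}\le c/2$ up to $\Theta^4$, so $H\le Pe^{12c}\le\Theta^4$.

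The function $V=e^{-c\xi/2}W$ satisfies $V''=(c^2/4-q(W))V$. While $0<sW<H$, the function $sV$ is therefore convex, which gives the lower bound.

Let $r$ be the larger of $P$ and the running maximum of $|W|$, and write $h=h_s(r)$. Then $|W''|\le c|W'|+hr$. On an arc where $|W'|\ge\max(P,r\sqrt h)$, we have $|dW'/dW|\le c+\sqrt h$, and $W$ varies by at most $r$. Hence $|W'|\le2(c+\sqrt h)r$. Integration over a length of at most $3$ gives $r<H$.

If $H>H_1:=Pe^{16c}$, the definition of $H$ forces $h_s(H_1)>c^2$. By (3.1), the ODE descends from $H$ to $H_1$ in time at most

$$\Lambda\int_{H_1}^H\frac{dy}{y\,h_s(y)}\le\frac{2\Lambda}c\int_{H_1}^H\frac{dy}{y\,(c+\sqrt{h_s(y)})}\le\frac{16\Lambda}c .$$

Finally, $|W|\le Y$ forces $|\xi|\le Ye^{2c}/P$, and there (5.5) gives $|W'|\ge P/2$.

(ii) Let $b$ be the smallest positive number such that $q\ge c^2$ on $[b,\infty)$. For large $c$ we have $\max(Y,u_*)<b\le\Theta^{1/2}$ and $q(b)=c^2$. By (3.1), $|F|\le\Lambda c^2\Theta\le P^2/4$ on $[0,b]$. Since $\mathcal E$ is nondecreasing, $|W'|\ge P/2$ whenever $0\le W\le b$.

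Where $W\ge b$, we have $V''\le-\frac34c^2V$. By Sturm comparison this stretch has length at most $4/c$. Thus $\xi_1\le4b/P+4/c\le1/2$. The upper bound on the slope follows from (5.6). ◁

In Case II we have $v[0]\le0$. The initial data and the pulses therefore form at most $N+1$ blocks of constant sign. By Fact I, $s_0=-1$, pulse $j$ has sign $s_j$, and $\tau_j$ is its starting time.

During pulse $k$, the profile $v[t]$ has at most $k$ sign changes by Fact I, and at least $k$ by (5.2). Fact II then shows that its zeros are simple. (Near a switching time, apply it on $[0,x']$ with $x'$ close to $2$.) Thus the sections $D_j(t)$ are exactly the nodal intervals of $v[t]$. For $t>\tau_j$, a continuous curve $\gamma_j(t)$ separates $D_{j-1}$ from $D_j$.

**Lemma 5.4 (Passing to the Next Hump):** *Let $C_2=30\Lambda$, and let $M$ be large in terms of $c$. Suppose that $j<N$, $s_j$ is mild, $\tau_{j+1}<t_0\le T/4$, $a\in[\Theta,\Theta^2]$, and*

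$$a_i(t_0)\le a\quad\text{for all }i\le j\text{ with }s_i\text{ mild}.\tag{5.11}$$

*Put $j'=j+1$ if both ends are mild, and $j'=j+2$ otherwise. Then $j'<N$ and $\tau_{j'+1}<t_0+C_2/c$. Moreover, (5.11) holds with $j,t_0,a$ replaced by $j'$, $t_0+C_2/c$, $ae^{C_2c}$.*

**Proof:** We take $s_j=-1$. The other sign occurs only when both ends are mild, and its proof is symmetric. Put

$$t_1=t_0+4/c,\qquad\xi=x-3+c(t-t_0).$$

Let $W(\xi)$ be the wave with $W(0)=0$ and $W'(0)=ae^{2c}$. Lemma 5.3 describes it on $[-3,3]$, where in the reflecting case part (i) is also applied at $\xi_1$. We take $M>\max|W|$.

At time $t_0$ we have $\xi\le-1$, so $W<-a$. Consequently,

$$u>W\quad\text{on the closures of }D_0(t_0),\dots,D_{j+1}(t_0).\tag{5.12}$$

Choose $\xi_*\in(0,1)$ with $W(\xi_*)>Y$ and $W>0$ on $(0,\xi_*]$. Along $\gamma_{j+1}$, the coordinate $\xi$ passes from below $-1$ to above $1$ during $[t_0,t_1]$.

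A path in $\{u<W\}$ can be continued past $x=0$, provided that no zero of $W$ other than $\xi=0$ has yet crossed $x=0$. Indeed, if it reaches that side, follow the side backward until just before reaching the point where $\xi=0$. By (B), the path can re-enter the interior and pass this point. At earlier times $u>W$ on $x=0$, so it cannot return there.

A *ridge* of $D_i$ is a path over $[t_0,t_1]$ that lies in $D_i$, or on $x=2$ during pulse $i$, and on which $s_i(u-W)>0$.

*Claim 1: $D_{j+1}$ has no ridge.* At a point of $\gamma_{j+1}$ with $\xi=\xi_*$, we have $u=\bar u<W$. A path in $\{u<W\}$ from this point would stay to the left of the ridge and reach time $t_0$. This contradicts (5.12).

*Claim 2: If the positive end is reflecting and $\tau_{j+2}<t_0$, then $D_{j+2}$ has no ridge.* Since $|W'|>Y$ where $|W|\le Y$, the function $W-\bar u$ crosses zero only upward in $x$ for $\xi<\xi_*$, and only downward for $\xi>\xi_*$.

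At some time $t^*<t_1$, the curve $\gamma_{j+1}$ meets the downward crossing. Just to its left we have $u<\bar u<W$, and just to its right we have $u>\bar u>W$. The zero $\xi_1$ has not yet reached $x=0$.

Suppose that a ridge exists. These two points then give paths $\pi_1<\pi_2$, in $\{u<W\}$ and $\{u>W\}$ respectively. Both stay to the left of the ridge and reach time $t_0$. By (5.12), $\pi_1(t_0)>\gamma_{j+2}(t_0)$. Let $t'<t^*$ be the first time at which $\pi_1=\gamma_{j+2}$.

On $[t_0,t']$, the path $\pi_2$ lies in $D_{j+2}$, so $W<u<\bar u$ along it. It starts with $\xi<\xi_*$ and cannot meet $\xi=\xi_*$. At time $t'$, both paths therefore lie in $\{\xi<\xi_*\}$, with $W>\bar u$ at $\pi_1(t')$ and $W<\bar u$ at $\pi_2(t')$. This requires a downward crossing, which is impossible there.

*Conclusion.* In the reflecting case, Claim 1 shows that pulse $j+1$ ends by time $t_1$, since otherwise $x=2$ would be a ridge. We then restart the construction at time $t_0+5/c$, with $ae^{2c}$ in place of $a$, so that Claim 2 applies. The new bound is valid because, by comparison, height bounds below $\Theta^4$ for mild humps away from $x=2$ grow at exponential rate at most $c^2/4$.

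In either case we now have a window $[t_0',t_1']$, with $\tau_{j'}<t_0'$ and $t_1'\le t_0+9/c$, in which $D_{j'}$ has no ridge. In this window $s_{j'}W<H:=H_{s_{j'}}(ae^{5c})$.

Put $y(t)=H$ if the end $s_{j'}$ is absorbing, and $y(t)=He^{c^2(t-t_0')/4}$ otherwise. This is a supersolution of the equation for $s_{j'}u$. Take $M>y(t_1')$.

If $a_{j'}(t_1')>y(t_1')$, the maximum principle gives a path in $D_{j'}\cap\{s_{j'}u>y\}$ that reaches time $t_0'$ or pulse $j'$. In the latter case, continue it along that pulse. This would be a ridge. Hence $a_{j'}(t_1')\le y(t_1')<M$, and pulse $j'$ has ended.

By Lemma 5.3(i) and comparison, $a_{j'}\le ae^{21c}$ at some time no later than $t_0+(9+16\Lambda)/c$. Up to time $t_0+C_2/c$, this bound and the bounds in (5.11) grow by a factor of at most $e^{C_2c/4}$. Since $21+C_2/4\le C_2$, the lemma follows. ◁

**Proof of Proposition 4.2 in Case II:** By Lemma 5.1, we may apply Lemma 5.4 with $j=0$, $t_0=T/20$ and $a=\Theta$. Iterate it

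$$\nu=\lfloor Tc/(5C_2)\rfloor$$

times. This takes time at most $T/5$, and the height bounds stay below $\Theta e^{Tc^2/5}\le\Theta^2$. We obtain at least $\nu$ mild humps with $\tau_{j+1}<T/4$. By comparison, each has $a_j\le\Theta^3$ throughout $I$.

For large $c$, Lemma 5.2 applies with $A=\Theta^3$, $\lambda=c^2/4$ and $\delta=T/c^2$. It gives $m(\rho)\ge\nu T/20$ for $\rho\le\beta:=\sqrt T/(4c)$. Therefore

$$\int_{\beta/2}^\beta m(\rho)\,d\rho\ge\frac{T^{5/2}}{1600\,C_2}.$$

Since $c$ can be arbitrarily large, (W) holds in Case II. ◁

**Proof of Proposition 4.3:** Put $B=4M$. We first record a consequence of Fact II.

Let $\phi''+f(\phi)=0$ on a compact interval in $[0,2)$, with $|\phi|\le R$ and with $|\phi'|>B$ wherever $|\phi|\le B$. Suppose that at each endpoint $u-\phi$ vanishes for all $t\in[0,T]$ or for none. Then

$$u-\phi\ \text{ has no multiple zero for }0<t<T.\tag{5.13}$$

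Indeed, $u_0-\phi$ is strictly monotone on each passage of $\phi$ through $[-B,B]$. Where $|\phi|\ge B$, and at the endpoints, $u[T]-\phi$ has the same sign as $u_0-\phi$. So the number of sign changes at time $T$ is at least the initial number, and no drop can occur.

Write $e(t,x)=u_x^2/2+F(u)$, which is continuous on $[0,T]\times[0,1]$.

If an end $s$ is not a source, comparison with $\dot y=\Lambda y\log(e+y)$ gives $su\le B'$, with $B'\ge B$ independent of $R$. This settles the case in which neither end is a source.

At a source end, the length of an excursion of a steady state tends to zero as its energy tends to infinity. Indeed, for any $\lambda>0$ we have $q\ge\lambda$ beyond some level. The part of the excursion beyond that level has length at most $\pi/\sqrt\lambda$, and the rest is traversed with arbitrarily large slope.

*One source end.* Say it is the positive one. For a large energy $E_2$, the steady arch above the level $-B'-1$ has length less than $1$. If $e(t,x)=E_2$ with $0<t<T$ and $x\le1$, then a translate of this arch is tangent to $u[t]$ at $x$. For $R$ larger than the amplitude of the arch, its restriction to $[0,2)$ contradicts (5.13). Since $e<E_2$ initially, we have $e\le E_2$ on $[0,T]\times[0,1]$. This bounds $u$ from above.

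*Two source ends.* Choose $E_1$ so large that $E_1>\max_{|y|\le B}F(y)+B^2/2$ and every energy level above or equal to $E_1$ is a single periodic orbit. Write $(\phi,\phi')=r(\sin\vartheta,\cos\vartheta)$. Let $Q$ bound the change of $\vartheta$ at energy $E_1$ over any length at most $2$.

Choose $E_2>E_1$ such that, at energy $E_2$, $\vartheta$ increases by more than $Q+2\pi$ over any length at least $1$. Let $R_0$ bound the amplitudes of these orbits.

Suppose that $e(t,x)\ge E_2$ for some $t<T$ and $x\le1$. Follow the broken line from $(0,0)$ to $(t,0)$ to $(t,x)$. On some subarc, $e$ goes from $E_1$ to $E_2$ while staying in $[E_1,E_2]$.

At each point of this subarc, let $\phi$ be the steady state tangent to $u$. By (5.1) and (5.13), $|\phi(2)|\le M$, and so $\phi'(2)\ne0$. Along the subarc, the continuously lifted angle of $\phi$ at $x=2$ therefore changes by less than $\pi$.

The angle at the point of tangency is that of $(u,u_x)$. It is constant along $x=0$, and it crosses multiples of $\pi$ only upward as $x$ increases. So it decreases by at most $\pi$.

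The rotation of $\phi$ between the point of tangency and $x=2$ thus increases by at most $2\pi$ along the subarc. This contradicts the choice of $E_2$. Hence $|u|\le R_0$ on $[0,T]\times[0,1]$. ◁

**Proof of Theorem 3.1:** Clearly (b) implies (c).

*(a) implies (b).* Let $g\in C_c^\infty(0,1)$ and $\varepsilon\in(0,1]$. We first steer any state with $\|u[0]\|\le r$ to within $2\varepsilon$ of $g$, in the sup norm and in arbitrarily short time.

In Case II, begin with a large admissible speed $c$ and the wave with $W(0)=0$, $W'(0)=-\Theta$. Followed backward from $0$, it increases to $r+1$ at some $\xi_0\in(-1,0)$. On $[0,3]$ it satisfies $-H<W\le-\Theta\xi$, by Lemma 5.3.

Apply the input $U=-H$ to (2.1), (2.2) for $0\le t\le2/c$. For large $c$, comparison with spatially constant barriers gives $-He^{c/2}\le u\le r+1$. Comparison with $W(\xi)$ on the region $\xi=x-2+ct>\xi_0$ then gives

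$$u(2/c,x)\le-\Theta x\le g(x).$$

In Case I this step is omitted.

Next, extend the current state and $g$ by zero to $[0,2]$. Let both evolve for a short time with zero boundary values. This produces a state $u_0$ and a reference solution $\bar u$ with bounded $C^1$ norms, and $u_0\le\bar u[0]$ in Case II.

Choose the horizon in Section 4 so short that (4.2) holds and $\bar u$ stays within $\varepsilon$ of $g$. Then (4.4) gives the required approximation. All times and bounds depend on the initial state only through $r$.

Now let $\hat u$ be a solution on $[0,T]$, with input $\hat U$ and $|\hat u|\le\hat Y$. Choose $g$ close to $\hat u[0]$ in $L^2$, with $\|g\|\le\hat Y$. By the above, there is a time $t_1\le T/4$ at which $\|u[t_1]\|\le\hat Y+1$ and $u[t_1]-\hat u[t_1]$ is as small as we wish in $L^2$.

Apply $\hat U$ for a short time, at most $T/4$, that depends only on $f,\hat Y,T$. During this time $|u|\le\hat Y+2$, and parabolic smoothing makes $z=u-\hat u$ as small as we wish in the sup norm.

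Finally, apply Fact III with $\tau=T/2$ and $a(t,x,z)=\int_0^1f'(\hat u+\zeta z)\,d\zeta$, where $z$ is clipped to $[-1,1]$ inside the integral. For small data the clipping is inactive, so $u$ reaches $\hat u$. Continue with $\hat U$ until time $T$.

*(c) implies (a).* This is the classical barrier argument (compare [2]). Suppose that (3.2) fails, say at the positive end. This end is absorbing, and the integral in (3.3) converges.

The steady state with $\psi(1/2)=A$ and $\psi'(1/2)=0$ blows up on both sides of $1/2$. By (3.1), the distance to blow-up is

$$\int_A^\infty\frac{du}{\sqrt{2(F(A)-F(u))}}\le\frac C{\sqrt{h_1(A)}}+C\int_A^\infty\frac{du}{u\sqrt{h_1(u)}}.$$

For large $A$ this is less than $1/2$. Every solution with $u[0]=-1$ then satisfies $u(t,1/2)\le A$, whatever the input.

On $(0,1/2)$, such a solution lies below the solution with initial value $-1$ and boundary values $0$ and $A$. The latter is negative at $x=1/4$ on a fixed initial time interval. So (c) fails. ◁

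**Proof of Corollary 3.2:** Necessity follows from Theorem 3.1. For sufficiency, let $k$ assign to each state an input that steers it to zero in time $T$, with $k(0)=0$. For small states use Fact III, which gives a linear bound on the solution. For the other states use the construction above with $g=0$ and $\hat u=0$. Its bounds are uniform on bounded sets of initial states, which gives $\kappa$. ◁

## 6. Back to the Motivating Example

For (2.3), the function $q(u)=\mu(e^u-1)/u$ is increasing, and $F(u)=\mu(e^u-1-u)\ge0$. So (A) and (3.2) hold for every $\mu>0$. Every bounded temperature profile can be brought exactly to zero, or to any other steady state, in any prescribed time.

It is instructive to replace $e^u-1$ by its Taylor polynomial of degree $n$. For odd $n$, the system is again globally controllable in every time. For even $n$, the negative end is absorbing and (3.2) fails. Thus the quadratic approximation lacks a property that the exponential has, although it grows far more slowly.

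Theorem 3.1 also decides the following cases.

| $f(u)$ | Globally controllable in every time |
|---|---|
| $\lvert u\rvert^{p-1}u$ or $(u_+)^p$, with $p>1$ | yes |
| $\sinh u$ or $ue^{u^2}$ | yes |
| $u\log^p(2+\lvert u\rvert)$, with $p>0$ | yes |
| $-u\log^p(2+\lvert u\rvert)$, with $p>0$ | if and only if $p\le2$ |
| a polynomial of degree at least $2$ with $f(0)=0$ | if and only if the degree is odd and the leading coefficient is positive |

The third row includes the range $p>2$ with the blow-up sign, which was left open in [3]. It is settled here for boundary control in one dimension.

## 7. Concluding Remarks

Within the class (A), Keller–Osserman absorption is the only obstruction to small-time global controllability and to prescribed-time stabilization from one boundary point. A source of any strength can be overcome.

The feedback of Corollary 3.2 uses the full state and exact knowledge of $f$, and we have proved no robustness property for it. Explicit and robust feedback laws under condition (3.2) remain to be found. We also do not know the exact condition when $f(u)/u$ oscillates too much to satisfy (A). Finally, the proof relies on the zero number, so nonlocal terms such as those in [9], systems, and higher dimensions will need other arguments.
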